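\documentclass[leqno]{article}
\usepackage{amssymb,amsfonts,amsmath,theorem}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\sr}{\mathsf{s}}
\newcommand{\pf}{\noindent\textsc{Proof.} }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Newton polygons and Brill--Noether loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the dimension of every Brill--Noether locus $W^r_d$ of the curve defined by a generic bivariate Laurent polynomial with given Newton polygon. It is the largest genus of a connected ruling of the polygon, a ruling being a certain closed walk in an affine symmetric group. The dimensions were previously known for curves in the plane and on Hirzebruch surfaces. We also prove that the gonality sequence of a non-degenerate curve is independent of the interior coefficients of its equation. The proofs use the symplectic geometry of a family of compactified Jacobians.
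\end{abstract}

\section{Introduction}

Let $f \in \CC[x^{\pm1},y^{\pm1}]$ have a two-dimensional Newton polygon $\Delta$, and let $C_f$ be the closure of its zero locus in the toric surface $\text{Tor}(\Delta)$. Suppose that $f$ is \emph{non-degenerate}: $C_f$ is smooth, avoids the torus-fixed points, and meets the toric boundary transversally. Then the genus $g$ of $C_f$ is the number of interior lattice points of $\Delta$ \cite{Kho}. We assume $g \geq 1$ throughout.

Castryck and Cools \cite{CC1} conjectured that the gonality can be read from $\Delta$ as well. Write $\text{lw}$ for the lattice width, $\Delta^{(1)}$ for the convex hull of the interior lattice points, and $\Upsilon = \text{Conv}\{(-1,-1),(1,0),(0,1)\}$.

\begin{theorem}[Kawaguchi, Castryck--Cools]
The gonality of $C_f$ is $\emph{lw}(\Delta^{(1)})+2$, unless $\Delta \cong 2\Upsilon$, in which case it is $3$.
\end{theorem}

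\pf See \cite{Kaw} and \cite{CC2}. \epf

The gonality records only the first degree in which a pencil appears. Brill--Noether theory asks for the dimensions of all the loci
\[ W^r_d(C) = \{ L \in \Pic^d(C) \mid h^0(L) \geq r+1 \}. \]
In particular it asks for the \emph{gonality sequence}, whose $r$th term is the least $d$ with $W^r_d(C) \neq \emptyset$. The gonality sequence is known for smooth plane curves (Noether, see \cite{Har}) and for curves on $\mathbb{P}^1 \times \mathbb{P}^1$ \cite{CDJP}. Larson and Vemulapalli \cite{LV} found all the dimensions for general curves in the plane and on Hirzebruch surfaces, that is, for special triangles and trapezia. Their method relies on a determinantal parametrization that is particular to these surfaces. See \cite{Vogt} for a survey.

This article treats all polygons. To $\Delta$ one attaches a doubly periodic arrangement of lines in $\RR^2$, parallel to its edges. A \emph{ruling} $\mu$ pairs off these lines at every height, subject to a local rule at the crossings. It has a genus $g(\mu)$, a degree, and a number $h^0(\mu)$, all defined by counting, and it may or may not be connected (Section~\ref{rulings}). Put
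\[ \rho_\Delta(r,d) = \max \{\, g(\mu) \mid \mu \text{ is a connected ruling},\ \deg \mu = d,\ h^0(\mu) \geq r+1 \,\}. \]
There are finitely many connected rulings of each degree, and they can be listed. We use the conventions $\max \emptyset = \dim \emptyset = -\infty$.

\begin{theorem} \label{main}
Let $r \geq 0$ and $d$ be integers. Every non-degenerate $f$ with Newton polygon $\Delta$ satisfies
\[ \dim W^r_d(C_f) \geq \rho_\Delta(r,d), \]
and equality holds on a dense Zariski open set of such $f$.
\end{theorem}

For the existence of linear series, genericity can be replaced by an explicit condition. Let $p_1,\dots,p_n$ be the points of $C_f$ on the toric boundary. Let $u_i = (a_i,b_i)$ be the primitive inward normal of the edge corresponding to $p_i$, so that $x$ and $y$ have orders $a_i$ and $b_i$ at $p_i$. The \emph{boundary value} $c_i \in \CC^*$ is the value of $x^{-b_i}y^{a_i}$ at $p_i$. The $c_i$ are the roots of the edge polynomials of $f$. One has $\sum u_i = 0$ and $\prod(-c_i) = 1$. We call $f$, or $(c_i)$, \emph{resonant} if some non-empty proper subset $I \subset \{1,\dots,n\}$ satisfies
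\[ \sum_{i \in I} u_i = 0 \qquad \text{and} \qquad \prod_{i \in I} (-c_i) = 1. \]

\begin{theorem} \label{constancy}
The gonality sequence of a non-degenerate curve $C_f$ depends only on the terms of $f$ on the boundary of $\Delta$. If $f$ is not resonant, then it depends only on $\Delta$: we have $W^r_d(C_f) \neq \emptyset$ if and only if $\rho_\Delta(r,d) \neq -\infty$.
\end{theorem}

If $\Delta$ has no non-trivial Minkowski decomposition into lattice polygons or segments, then no $f$ is resonant. So in that case all non-degenerate curves have the same gonality sequence.

Rulings in this setting are due to Graber, Hu and Zaslow \cite{GHZ}, who build on \cite{GK,TWZ}. For generic boundary values they decompose the mirror of the relative compactified Jacobian into cells indexed by rulings, and use this to count rational curves. The local mechanism goes back to Deodhar \cite{Deo} and to Henry and Rutherford \cite{HR}. Mellit \cite{Mel} found similar cells in character varieties, on which the symplectic form comes from a torus. Affine permutations also govern the Brill--Noether theory of covers of $\mathbb{P}^1$ \cite{Pfl}.

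A cell decomposition only describes the union of the loci $W^r_d(C_f)$ over all $f$, and a cell might lie over special curves only. Excluding this is already the main difficulty in \cite{LV}. The new ingredient here is Theorem~\ref{dominance}, which shows that some cell of maximal dimension dominates the space of curves. Bayer \cite{Bay} proved a statement of this kind for K3 surfaces of Picard rank one, by a different method.

The remaining sections are arranged as follows.

In Section~\ref{rulings} we define rulings, and find the exceptional pencil for $2\Upsilon$ as an example.

In Section~\ref{symplectic} we set up the symplectic form on the family of compactified Jacobians with fixed boundary values.

In Sections~\ref{sheaves} and~\ref{cells} we derive a version of the decomposition of \cite{GHZ}. It allows resonance, keeps track of $h^0$, and shows that the cells are coisotropic.

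In Section~\ref{dominant} we prove the dominance theorem.

In Section~\ref{conclusion} we deduce Theorems~\ref{main} and~\ref{constancy}, and state what remains open.

\section{Rulings of a lattice polygon} \label{rulings}

The vectors $u_1,\dots,u_n$ depend only on $\Delta$: each inward normal is repeated as often as the lattice length of its edge. After a unimodular change of coordinates, $\Delta$ has no horizontal edge, so all $a_i \neq 0$. Its height is $k = \sum_{a_i>0} a_i$.

Choose $\gamma_1,\dots,\gamma_n \in (0,1)$ such that $1,\gamma_1,\dots,\gamma_n$ are linearly independent over $\mathbb{Q}$. The \emph{lines of type $i$} are
\[ \{ (s,t) \in \RR^2 \mid a_i s + b_i t = j + \gamma_i \}, \qquad j \in \ZZ. \]
They are called \emph{positive} or \emph{negative} according to the sign of $a_i$. The group $\ZZ^2$ permutes them transitively, with stabilizer generated by $(-b_i,a_i)$. Modulo translation by $(1,0)$ they form $|a_i|$ \emph{classes}. We write $P(t)$ for the abscissa of a line $P$ at height $t$.

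A \emph{crossing} is an intersection point of two lines of the same sign. There is none at height $0$. All crossings at a given height involve the same two types, so they concern disjoint pairs of lines and can be treated one at a time. Modulo $\ZZ^2$ there are $\sum |\det(u_i,u_j)|$ crossings, the sum being over pairs of the same sign. Cutting $\Delta$ along the chord from its top to its bottom vertex shows that this is twice the area of $\Delta$. By Pick's formula it equals $2g-2+n$.

\medskip
\noindent\textbf{Definition.} A \emph{ruling} $\mu$ assigns to each height $t$ without crossings a bijection $\mu_t$ from the positive lines to the negative lines. We call $P$ and $\mu_t(P)$ \emph{partners}. Two lines of the same sign are \emph{inverted} if their left-to-right order is opposite to that of their partners. We require:
\begin{itemize}
\item $\mu_t(P+(1,0)) = \mu_t(P)+(1,0)$ and $\mu_{t+1}(P+(0,1)) = \mu_t(P)+(0,1)$;
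\item as $t$ increases, $\mu_t$ changes only at crossings, where the two crossing lines may exchange partners;
\item such an exchange is forbidden if the two lines are inverted just below the crossing.
\end{itemize}

A crossing where partners are exchanged is a \emph{switch}. Any other crossing is a \emph{descent} if the two lines are inverted just below it, and an \emph{ascent} if not. Modulo $(1,0)$, the number of inverted pairs of positive lines is finite. It increases by one at an ascent, decreases by one at a descent, and is unchanged at a switch. By periodicity, modulo $\ZZ^2$ there are equally many ascents and descents. Call this number $\alpha$, and let $\sigma$ be the number of switches modulo $\ZZ^2$.

Join $i$ and $j$ if a line of type $i$ is at some height the partner of a line of type $j$. This partitions $\{1,\dots,n\}$ into $\kappa$ \emph{components}, and $\mu$ is \emph{connected} if $\kappa=1$. Define
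\begin{gather*}
g(\mu) = \tfrac12(\sigma - n) + \kappa, \qquad \deg \mu = g-1+h^0(\mu)-h^1(\mu), \\
h^0(\mu) = \#\{P \mid \mu_0(P)(0) < 0 < P(0)\}, \quad h^1(\mu) = \#\{P \mid P(0) < 0 < \mu_0(P)(0)\}.
\end{gather*}
Since $2\alpha+\sigma = 2g-2+n$, we have
\begin{equation} \label{ascents}
\alpha = g - g(\mu) + \kappa - 1.
\end{equation}
Thus $g - \rho_\Delta(r,d)$ is the least number of ascents of a connected ruling of degree $d$ with $h^0 \geq r+1$.

\begin{lemma} \label{balanced}
Let $I$ be a component of a ruling, and let $\sigma_I$ be its number of switches modulo $\ZZ^2$. Then $\sum_{i\in I} u_i = 0$ and $\sigma_I \equiv |I| \bmod 2$.
\end{lemma}

\pf The positive and negative classes with types in $I$ are in bijection, so $\sum_I a_i = 0$. Sum $P(t) - \mu_t(P)(t)$ over the positive classes with types in $I$. The result is unaffected by switches, is periodic in $t$, and has slope $-\sum_I b_i$. Hence $\sum_I b_i = 0$.

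Translation by $(0,1)$ permutes the $|a_i|$ classes of type $i$ cyclically, and each switch changes the bijection on classes by a transposition. Comparing $\mu_0$ with $\mu_1$ gives $(-1)^{\sigma_I} = \prod_I (-1)^{|a_i|-1} = (-1)^{|I|}$. \epf

For computations, number the positive lines at height $0$ from left to right, with the origin between positions $0$ and $1$. Do the same for the negative lines, and let the numbers stay with the positions as $t$ grows. Then $\mu_t$ becomes a permutation $w_t$ of $\ZZ$ with $w_t(j+k) = w_t(j)+k$. A crossing in positions $j,j+1$ offers multiplication by the simple reflection $\sr_j$, on the right for positive lines and on the left for negative ones. If the multiplication shortens $w_t$, it must be carried out. Otherwise one may carry it out (an ascent) or stay (a switch). The walk must close up, in the sense that $w_1(j) = w_0(j+m)-m$ with $m = \sum_{a_i<0} b_i$.

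\medskip
\noindent\textbf{Example.} Let $\Delta = 2\Upsilon$, so that $g=k=4$ and $m=2$. The normals are $(2,-1)$, $(-1,-1)$ and $(-1,2)$, each taken twice. Choose the $\gamma_i$ so that at height $0$ both lines in position $j$ pass close to $((2j-1)/8,0)$, with the normal $(-1,2)$ in the even negative positions. Only negative lines cross. They do so in six layers, which offer $\{\sr_0,\sr_2\}$ and $\{\sr_1,\sr_3\}$ alternately. Consider the walk
\[ \sr_0\sr_1\sr_3\sr_0 \to \sr_1\sr_3\sr_0 \to \sr_0 \to \sr_2 \to \sr_1\sr_3\sr_2 \to \sr_2\sr_1\sr_3\sr_2 \to \sr_2\sr_1\sr_3\sr_2 . \]
It closes up and has four ascents. Its first term maps $-1,0,1,2$ to $1,2,-1,0$, so $h^0=h^1=2$ and the degree is $3$. At height $0$ the partners link the six types in two groups of three, and the switch in the first layer joins these groups. So this is a connected ruling of genus $0$. It accounts for the $g^1_3$ that the lattice width does not see.

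\section{The family of compactified Jacobians} \label{symplectic}

Fix a degree $d$ and the boundary values $(c_i)$ of some non-degenerate polynomial. In particular $c_i \neq c_j$ if $u_i = u_j$ and $i \neq j$. Translate $\Delta$ so that its top vertex is $(0,k)$. The polynomials with Newton polygon $\Delta$ and these boundary values, monic in $y$, form an affine space $\Aff$ of dimension $g$. Its coordinates are the interior coefficients.

For $f \in \Aff$, the curve $C_f$ is reduced of arithmetic genus $g$ and smooth at $p_1,\dots,p_n$. The map $x : C_f \to \mathbb{P}^1$ is finite of degree $k$. Let $B \subset \Aff$ be the open set of irreducible polynomials. The boundary points of a proper factor of $f$ would give a resonance, so $B=\Aff$ in the non-resonant case.

Resolve $\text{Tor}(\Delta)$ torically and blow up $p_1,\dots,p_n$, obtaining a surface $Y$. Let $U\subset Y$ be the complement of the strict transform of the toric boundary. The form $\omega_U = \frac{dx}{x}\wedge\frac{dy}{y}$ is symplectic on $U$, and every $C_f$ embeds in $U$, with self-intersection $2g-2$. The map $\varphi \mapsto \text{Res}(\varphi\,\omega_U/f)$ identifies $T_f\Aff$ with $H^0(\omega_{C_f})$. Dually,
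\[ T_f^*B = H^1(\mathcal{O}_{C_f}) = \Lie G_f, \qquad G_f := \Pic^0(C_f). \]

Let $\pi : M \to B$ be the relative compactified Jacobian. Its fibre $M_f$ parametrizes the torsion-free sheaves of rank one on $C_f$ with Euler characteristic $d+1-g$. The map $\pi$ is projective, and there is a universal sheaf because $p_1$ gives a section through the smooth locus \cite{AK}. Each $M_f$ is irreducible of dimension $g$, with the line bundles as a dense open subset \cite{AIK}. The group $G_f$ acts on $M_f$ by tensor product. Write $X_\xi$ for the vector field along $M_f$ defined by $\xi \in T^*_fB$.

The variety $M$ is irreducible of dimension $2g$, and it is smooth, as in \cite{Muk}. Indeed, a first-order deformation of a sheaf $F$ on $Y$ determines that of its support, so $T_FM$ injects into $\text{Ext}^1_Y(F,F)$. Since $F$ is simple and $K_Y$ is trivial near $C_f$, this space has dimension $C_f^2+2 = 2g$.

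We need the symplectic form of Mukai and Beauville \cite{Muk,Bea}, together with its behaviour at infinity. Call a regular form on a smooth variety \emph{logarithmic} if it has at most logarithmic poles on a normal crossings compactification. This property is preserved by pull-back, and can be tested after a dominant generically finite pull-back. The logarithmic $p$-forms make up $F^pH^p$ of the mixed Hodge structure \cite{Del}. Hence those on a vector bundle come from the base, and those on a torus are translation invariant.

\begin{lemma} \label{form}
There is a symplectic form $\omega$ on $M$ such that, for a fixed choice of sign,
\begin{equation} \label{hamilton}
\omega(X_\xi, v) = \pm\, \xi(d\pi(v)) \qquad (F \in M_f,\ v \in T_FM,\ \xi \in T^*_fB).
\end{equation}
Suppose given finitely many smooth varieties $T \to \Aff$, each with a flat family of rank one torsion-free sheaves of degree $d$. Then $\omega$ can be chosen so that its pull-back to each $T|_B$ extends to a logarithmic form on $T$.
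\end{lemma}

\pf Include $M$ among the varieties $T$. Write $F(m) = F \otimes x^*\mathcal{O}(m)$. Choose $m$ such that $F(m-1)$ is globally generated with $H^1=0$ for all sheaves $F$ in the families. Let $\mathcal{V} \to T$ be the vector bundle with fibres $H^0(F(m))$. Let $\Omega \subset \mathcal{V}$ be the open set of sections that vanish on no component of the curve. Its complement has codimension at least two.

The cokernel of a section in $\Omega$ has a fixed finite length $l$, so its support defines a morphism $\Omega \to \text{Sym}^lU$. By Mumford's construction \cite[\S1]{Mum}, $\omega_U$ induces a regular $2$-form on $\Omega$, compatibly with base change. On a generically finite cover where the $l$ points $q_j$ are ordered, it is $\sum q_j^*\omega_U$. So it is logarithmic. It therefore extends to a logarithmic form on $\mathcal{V}$, and descends to $T$. For $T = M$, call the result $\omega$.

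By continuity it suffices to check (\ref{hamilton}) when $C_f$ is smooth. Take a section of $F(m)$ with simple zeros $q_j$, and lift $X_\xi$ and $v$ to $\mathcal{V}$. The lifts move $q_j$ by vectors $\xi_j$ and $v_j$, with $\xi_j$ tangent to $C_f$. The normal component of $v_j$ is prescribed by $d\pi(v)$. If $\eta \in H^0(\omega_{C_f})$ corresponds to $d\pi(v)$, this says that $\omega_U(\xi_j,v_j) = \pm\eta(\xi_j)$. By Abel's theorem $\sum \eta(\xi_j) = \xi(\eta)$, which gives (\ref{hamilton}).

At a line bundle, $d\pi$ is surjective and the $X_\xi$ span its kernel. So (\ref{hamilton}) shows that $\omega$ is non-degenerate there. The other sheaves form a subset of codimension at least two. Hence $\omega^g$ vanishes nowhere. \epf

\section{The ruling of a sheaf} \label{sheaves}

Let $V$ be a vector space of dimension $k$ over $K = \CC((x))$. A \emph{frame} is a family $(v_P)$ indexed by the positive lines, such that $v_{P+(1,0)} = xv_P$ and representatives of the $k$ classes form a $K$-basis. At height $t$ a frame defines the valuation
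\[ \textstyle \nu_t\left(\sum \lambda_P v_P\right) = \min\{ P(t) \mid \lambda_P \neq 0\}, \qquad \lambda_P \in \CC. \]
Given $y \in \text{GL}(V)$, a \emph{positive sweep} is a family $(\nu_t)_{t \in \RR}$ which, locally in $t$, is defined by a frame, and which satisfies $\nu_{t+1}(yv) = \nu_t(v)$.

At a height without crossings, the space $\gr_P = \{\nu_t \geq P(t)\}/\{\nu_t > P(t)\}$ is one-dimensional. Local frames identify these spaces for all $t$, independently of the frames chosen. If $P$ has type $i$, then $x^{-b_i}y^{a_i}$ acts on $\gr_P$ by a scalar, the \emph{monodromy} of type $i$. \emph{Negative sweeps} are defined in the same way, using the negative lines, $\CC((x^{-1}))$, and $\max$ in place of $\min$.

Let $F$ be a rank one torsion-free sheaf on $C_f$, with $f \in \Aff$. Its sections over $C_f \setminus \{p_1,\dots,p_n\}$ form a free module $N$ of rank $k$ over $R=\CC[x^{\pm1}]$, on which $y$ acts. We have $N \otimes_R K = \bigoplus_{a_i>0} V_i$, where $V_i$ is the space of formal Laurent sections at $p_i$. Put
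\begin{equation} \label{model}
\nu_t^+(v) = \min_{a_i>0} \frac{\ord_{p_i}(v_i) + \gamma_i - b_it}{a_i}.
\end{equation}
This is a positive sweep with monodromies $c_i$. Taking the maximum over the $i$ with $a_i<0$ gives a negative sweep $\nu^-$.

\begin{lemma} \label{dictionary}
The assignment $F \mapsto (N,y,\nu^+,\nu^-)$ is a bijection between isomorphism classes of
\begin{itemize}
\item rank one torsion-free sheaves on the curves $C_f$, $f \in \Aff$;
\item free $R$-modules of rank $k$ with an automorphism, a positive sweep and a negative sweep, having monodromies $(c_i)$.
\end{itemize}
Moreover, the sweeps are determined by $y$ and $\nu_0^\pm$.
\end{lemma}

\pf Let $\nu$ be a positive sweep on $(V,y)$ with these monodromies. We show that it has the form (\ref{model}).

Let $P$ and $P'$ cross, with $P$ on the right below the crossing. Suppose that a frame $(v_P)$ defines $\nu$ just below the crossing. It differs by a triangular matrix from a frame that is valid on both sides. This gives:
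\begin{itemize}
\item[$(*)$] there is a unique $z \in \CC$ such that replacing $v_{P'}$ by $v_{P'}+zv_P$, and likewise for the translates by $\ZZ\cdot(1,0)$, yields a frame valid on both sides of the crossing.
\end{itemize}
Two lines meet only once, so $P$ is to the right of $P'$ at all lower heights. The new frame thus remains valid at all lower heights where the old one was.

Start at height $0$ and apply $(*)$ at every crossing above. The corrections to a given $v_{P'}$ involve distinct lines $P$, with $P(0) \to +\infty$, so they converge. Then do the same downwards. We obtain a single frame that is valid for all $t$.

For $\beta \in \mathbb{Q}$, let $V_\beta$ be the $K$-span of the $v_P$ whose type has $b_i/a_i=\beta$. Its non-zero elements are exactly the $v$ for which $\nu_t(v)+\beta t$ is constant. So $V_\beta$ is stable under $y$, and $\nu_0(yv) = \nu_0(v)+\beta$ on it.

Let $(a,b)$ be the common normal of these types. The operator $w = x^{-b}y^a$ on $V_\beta$ preserves $\nu_0$, and acts on the graded pieces by the pairwise distinct scalars $c_i$. By Hensel's lemma, $V_\beta$ splits accordingly into subspaces $V_i$, with projectors in $\CC[[x]][w]$. These projectors commute with $y$ and do not decrease $\nu_0$. Hence $\dim_K V_i = a$, and $\nu_0$ is the minimum of its values on the components.

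The eigenvalues of $y$ on $V_i$ have valuation $b/a$. So its characteristic polynomial is irreducible, and defines a branch on which $\ord x = a$, $\ord y = b$, and $w$ has the value $c_i$ at the centre. The space $V_i$ is a line over the local field of this branch. A suitable monomial is a uniformizer, so $\ord_{p_i} := a\nu_0 - \gamma_i$ is a $\ZZ$-valued valuation on this line. This proves (\ref{model}). The $V_i$ are determined by $y$, so the sweep is determined by $y$ and $\nu_0$.

Now apply this to both sweeps of a quadruple. The characteristic polynomial $f$ of $y$ has the left and right boundary of $\Delta$ as its Newton polygons at $x=0$ and $x=\infty$, and has boundary values $c_i$. So $f \in \Aff$. As $f$ is square-free, $N$ is a rank one torsion-free sheaf on $C_f\setminus\{p_1,\dots,p_n\}$. Extend it over each $p_i$ by the condition $\ord_{p_i} \geq 0$. This is the inverse construction. \epf

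Let $t$ be a height without crossings. The valuations $\nu_t^\pm$ extend $N$ to a vector bundle on $\mathbb{P}^1$ with complete flags over $0$ and $\infty$. By the Birkhoff decomposition \cite[Ch.~8]{PS}, such a bundle splits into line bundles compatibly with both flags. So $N$ has an \emph{adapted basis} $(e_P)$. This is a $\CC$-basis which is a frame for $\nu_t^+$, and which becomes a frame for $\nu_t^-$ when $e_P$ is attached to the negative line $\mu_t(P)$, for some bijection $\mu_t$.

For $s,s' \in \RR$, the conditions $\nu_t^+ \geq s$ and $\nu_t^- \leq s'$ define a twist $F(D)$. Here $D$ is supported on the $p_i$, and $|\deg D + k(s-s')|<n$. Computing \v{C}ech cohomology in an adapted basis gives
\begin{equation} \label{cech}
\begin{aligned}
h^0(F(D)) &= \#\{P \mid P(t) \geq s,\ \mu_t(P)(t) \leq s'\}, \\
h^1(F(D)) &= \#\{P \mid P(t) < s,\ \mu_t(P)(t) > s'\}.
\end{aligned}
\end{equation}
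In particular $\mu_t$ is uniquely determined by $F$. For $t=s=s'=0$ we have $D=0$.

Any two adapted bases at height $t$ differ by an element of the group $H_t$ of $R$-linear maps
\[ \textstyle e_P \mapsto \tau_Pe_P + \sum_{P'} \lambda_{P,P'}e_{P'}, \qquad \tau_P \in \CC^*, \]
where $P'$ runs over the lines to the right of $P$ that are inverted with it.

Now carry an adapted basis through a crossing of positive lines $P,P'$, with $P$ and $z$ as in $(*)$. There are three cases.
\begin{itemize}
\item The two lines are inverted. Then $e_{P'}+ze_P$ has the same leading term for $\nu^-$ as $e_{P'}$, and we use it as the new $e_{P'}$. This is a descent, with $z \in \CC$.
\item They are not inverted and $z=0$. The basis stays adapted. This is an ascent.
\item They are not inverted and $z \neq 0$. Then
\[ e'_{P'} = e_{P'}+ze_P, \qquad e'_P = -z^{-1}e_{P'} \]
give an adapted basis in which $P$ and $P'$ have exchanged partners. This is a switch, with $z \in \CC^*$.
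\end{itemize}
Negative crossings are symmetric. Consider the image in $\gr_\ell$ of the basis vector attached to a line $\ell$. These leading terms never change, with one exception: at a switch, those of the two partner lines are multiplied by $z$ and $-z^{-1}$.

Thus $\mu(F) = (\mu_t)$ is a ruling. By (\ref{cech}) it has the same $h^0$, $h^1$ and degree as $F$. Put
\[ M_\mu = \{F \in M \mid \mu(F) = \mu\}. \]
For $F \in M$ we have $h^0(F(D))=0$ in negative degree and $h^1(F(D)) = 0$ in degree above $2g-2$. So by (\ref{cech}), partners are always at horizontal distance at most $(|d|+2g+n)/k$. Hence only finitely many $M_\mu$ are non-empty. They are locally closed, again by (\ref{cech}).

\section{The cells are coisotropic} \label{cells}

An irreducible closed subvariety $Z \subset M$ is \emph{coisotropic} if $(T_FZ)^\perp \subset T_FZ$ at its general point $F$.

\begin{theorem} \label{cell}
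Let $\mu$ be a ruling of degree $d$.
\begin{itemize}
\item[(a)] If $M_\mu$ is non-empty, then it is irreducible of dimension $g+g(\mu)$, and its closure is coisotropic.
\item[(b)] If $(c_i)$ is not resonant, then $M_\mu$ is non-empty if and only if $\mu$ is connected.
\end{itemize}
\end{theorem}

\pf \emph{Parameters.} Take a free module $N$ with a basis $(e^0_P)$, declared to be adapted at height $0$ with bijection $\mu_0$. For the crossings between heights $0$ and $1$, taken modulo $(1,0)$, choose $z \in \CC$ at each descent and $z \in \CC^*$ at each switch. The moves of Section~\ref{sheaves} then define valuations $\nu_t^\pm$ for $0 \leq t \leq 1$, and a basis $(e^1_P)$ adapted at height $1$. Choose $\eta \in H_1$, with diagonal entries $\tau_P$, and define $y$ by
\[ y\,e^0_{P-(0,1)} = \eta\, e^1_P. \]
Extending periodically, we get two sweeps with ruling $\mu$. Every quadruple with ruling $\mu$, equipped with an adapted basis at height $0$, arises from exactly one choice of parameters. If $\dim H_0 = \dim H_1 = k+\iota$, the parameter space is $(\CC^*)^{\sigma+k} \times \CC^{\alpha+\iota}$.

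\emph{Monodromies.} Follow the leading terms from height $0$ to height $1$. Each class of lines picks up factors $z$ or $-z^{-1}$ from the switches in which it is a partner. It also picks up a factor $\tau_P$, where the class is that of $P$ or of $\mu_1(P)$. The product of these factors over the classes of type $i$ is the monodromy if $a_i>0$, and its inverse if $a_i<0$.

Form a graph $\Gamma$ on $\{1,\dots,n\}$. It has one edge for each $\tau_P$, joining the types of $P$ and $\mu_1(P)$, and one edge for each switch, joining the types of the two partner lines. Passing the switches one by one shows that $\Gamma$ and $\mu$ have the same components. Each of the $\sigma+k$ torus parameters enters the monodromies at the two ends of its edge, with opposite exponents. So up to one sign per switch, the monodromy map $(\CC^*)^{\sigma+k} \to (\CC^*)^n$ is the boundary map of $\Gamma$ with coefficients in $\CC^*$.

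It follows that $(c_i)$ is attained if and only if $\prod_I c_i = (-1)^{\sigma_I}$ for each component $I$. In that case the parameters with monodromies $(c_i)$ form a variety
\[ T = \Theta \times \CC^{\alpha+\iota}, \]
where $\Theta$ is a translate of the torus $H_1(\Gamma,\CC^*)$, of dimension $\sigma+k-n+\kappa$. Lemmas~\ref{balanced} and~\ref{dictionary} now give (b), because $B=\Aff$ in the non-resonant case.

\emph{Dimension.} The sheaves given by Lemma~\ref{dictionary} form a flat family over $T$. Indeed, $x_*F$ is a vector bundle $E$ on $\mathbb{P}^1$ that does not depend on the parameters, and the matrix of $y$ depends algebraically on them. This defines an action of the family of algebras $x_*\mathcal{O}_{C_f}$ on $E$ over $\CC^*\times T$. The action is regular at $0$ and $\infty$ for each point of $T$, hence it is regular on $\mathbb{P}^1\times T$.

So we have a surjective morphism $T|_B \to M_\mu$, and $M_\mu$ is irreducible if it is non-empty. A point of $T$ is determined by its matrix $y$. In these terms the fibres are the orbits of $H_0$ under conjugation, with stabilizer $\text{Aut}(F)=\CC^*$. Using (\ref{ascents}),
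\[ \dim M_\mu = (\sigma+k-n+\kappa)+(\alpha+\iota)-(k+\iota-1) = g+g(\mu). \]

\emph{Coisotropy.} Apply Lemma~\ref{form} to the finitely many $T$ with $M_\mu \neq \emptyset$. The pull-back of $\omega$ extends to a logarithmic form on $T$. So it comes from a translation invariant form on $\Theta$.

Rescaling the basis $(e^0_P)$ gives an action of $(\CC^*)^k$ on $T$ which preserves the fibres over $M_\mu$. It acts on $\Theta$ by translations. Suppose that a rescaling acts trivially on $\Theta$. Then the two basis vectors involved in each switch are scaled equally, so the scale of the vector attached to a line does not change with the height. Since the $\tau_P$ are fixed too, this scale depends only on the type of the line. It is therefore constant on each component of $\mu$.

Hence the orbits in $\Theta$ have dimension at least $k-\kappa$. Their tangent spaces lie in the kernel of our form, whose rank is thus at most
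\[ (\sigma+k-n+\kappa)-(k-\kappa) = 2g(\mu). \]
At a general point of $M_\mu$, the kernel of $\omega|_{M_\mu}$ therefore has dimension at least $g-g(\mu)$. This is the codimension of $M_\mu$, so the kernel is all of $(TM_\mu)^\perp$. \epf

Part (b) and the bound on the distance between partners show that the connected rulings of degree $d$ can be found by a finite search.

\section{A cell that dominates} \label{dominant}

For $f \in B$, let $\psi : \tilde C_f \to C_f$ be the normalization, and let $A_f$ be the kernel of $\psi^* : G_f \to \Pic^0(\tilde C_f)$. It is a connected affine group, of positive dimension exactly when $C_f$ is singular. For $Z \subset M$ we write $Z_f = Z \cap M_f$.

\begin{lemma} \label{linebundle}
Every coisotropic subvariety $Z \subset M$ contains a line bundle.
\end{lemma}

\pf Take a general $F \in Z$, lying over $f$. Put $L = T_FZ$ and $Q = \ker d\pi_F$. By generic smoothness, $Z_f$ is smooth at $F$ with tangent space $L \cap Q$. By (\ref{hamilton}), the vectors $X_\xi(F)$ span $Q^\perp$, so $Q^\perp \subset Q$.

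The differential of the action map $G_f \times Z_f \to M_f$ at $(1,F)$ has image $(L\cap Q)+Q^\perp$. The orthogonal of this subspace is $(L^\perp \cap Q)+Q^\perp$, which is contained in it. So the image has dimension at least $g$. Therefore $G_f\cdot Z_f$ is dense in $M_f$ and contains a line bundle. Then so does $Z_f$. \epf

The first part of the next lemma is Ng\^o's argument for $\delta$-regularity \cite{Ngo}. The second is familiar from the study of characteristic foliations, see e.g.\ \cite{Abu}.

\begin{lemma} \label{flow}
Let $S \subset B$ be closed and irreducible, let $f \in S$ be general, and let $\mathfrak{n} \subset T_f^*B = \Lie G_f$ be the conormal space of $S$ at $f$.
\begin{itemize}
\item[(a)] We have $\Lie A_f \subset \mathfrak{n}$.
\item[(b)] If $Z\subset \pi^{-1}(S)$ is coisotropic, then $Z_f$ is stable under $\exp(\mathfrak{n})$.
\end{itemize}
\end{lemma}

\pf (a) On a dense open subset of $S$, the dimension $\delta$ of $A_f$ is constant. Over this subset, let $\Phi$ be the closed locus of sheaves $F$ for which $\xi \mapsto X_\xi(F)$ has a kernel of dimension at least $\delta$. Pulling back to $\tilde C_f$ shows that the stabilizer of any $F$ lies in $A_f$. So on $\Phi$ the kernel equals $\Lie A_f$.

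The locus $\Phi$ contains the push-forwards of line bundles on $\tilde C_f$, so it dominates $S$. By generic smoothness, there is an $F \in \Phi_f$ with $T_fS \subset d\pi(T_FM)$. By (\ref{hamilton}), $\Lie A_f$ annihilates $d\pi(T_FM)$.

(b) Let $\varphi$ be a polynomial vanishing on $S$. By (\ref{hamilton}), the vector field $X_{d\varphi}$ on $M$ is orthogonal to $Z$, hence tangent to it. So its flow preserves $Z$. On $M_f$ this flow is the action of $\exp(\CC\, d\varphi_f)$. The covectors $d\varphi_f$ fill up $\mathfrak{n}$. \epf

In (\ref{cech}), take $t=s=0$ and let $s'$ vary. This gives a chain of divisors $(D_j)_{j\in\ZZ}$ with $D_0=0$, in which each $D_j-D_{j-1}$ is a single boundary point. Put $\lambda_F(j) = h^0(F(D_j))$. The function $\lambda_F$ depends only on $\mu(F)$, and we order such functions pointwise. Then
\[ M^{\geq\lambda} = \{\lambda_F \geq \lambda\}, \qquad M^{\lambda} = \{\lambda_F = \lambda\}, \qquad M^{>\lambda} = M^{\geq \lambda}\setminus M^\lambda \]
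are unions of cells $M_\mu$, and the first and the last are closed.

\begin{lemma} \label{theta}
Let $\lambda$ be one of these functions and let $Z \subset M^{\geq\lambda}$ be a closed subvariety. Then $Z \cap M^{>\lambda}$ is the zero set of a section $\vartheta$ of a line bundle on $Z$ that is ample on each $Z_f$.
\end{lemma}

\pf Choose $l$ such that $h^0(F(D_{-l})) = h^1(F(D_l)) = 0$ on $M$. The spaces $H^0(F(D_l))$ form a subbundle $\mathcal{E}$ of the bundle $\mathcal{G}$ with fibres $F(D_l)/F(D_{-l})$. The latter has a complete flag of subbundles $\mathcal{G}_j$ with fibres $F(D_j)/F(D_{-l})$, and $\mathcal{E}$ meets $\mathcal{G}_j$ in $H^0(F(D_j))$.

Let $j_1<\dots<j_q$ be the jumps of $\lambda$ in $(-l,l]$, where $q$ is the rank of $\mathcal{E}$. On $Z$ we have $\dim (\mathcal{E}\cap\mathcal{G}_{j_i}) \geq i$ for all $i$. So $\det\mathcal{E}$ lies in $\mathcal{G}_{j_1}\wedge\dots\wedge\mathcal{G}_{j_q}$, and projection gives a map
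\[ \textstyle \vartheta : \det\mathcal{E} \to \bigotimes_i \mathcal{G}_{j_i}/\mathcal{G}_{j_i-1}. \]
This Pl\"ucker coordinate is non-zero exactly where $\lambda_F = \lambda$.

Normalize the universal sheaf along $p_1$. The smooth locus of $C_f$ is connected, so the line bundles $F \mapsto F|_{p_i}$ are algebraically trivial on $M_f$. Hence so are the $\mathcal{G}_j/\mathcal{G}_{j-1}$, and $(\det\mathcal{E})^{-1}$ is algebraically equivalent to the theta bundle. That bundle is ample on the compactified Jacobian of any integral curve \cite{Sou}. \epf

\begin{theorem} \label{dominance}
If $W = \{F \in M \mid h^0(F) \geq r+1\}$ is non-empty, then it has an irreducible component of maximal dimension that maps onto $B$.
\end{theorem}

\pf Let $e = \dim W$. Choose $\lambda$ maximal among the functions with $\lambda(0) \geq r+1$ and $\dim M^\lambda = e$. Then $M^{>\lambda} \subset W$ has dimension at most $e-1$.

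Let $Z$ be the closure of an $e$-dimensional cell in $M^\lambda$, and put $\partial Z = Z \cap M^{>\lambda}$. By Lemma~\ref{theta}, every component of $\partial Z$ has dimension $e-1$. Such a component is therefore a component of $M^{>\lambda}$, and so it is the closure of a cell. By Theorem~\ref{cell}, \emph{both $Z$ and all components of $\partial Z$ are coisotropic}.

Let $S = \pi(Z)$, which is closed, and suppose that $S \neq B$. Take a general $f \in S$, with conormal space $\mathfrak{n} \neq 0$. By Lemma~\ref{flow}, both $Z_f$ and $(\partial Z)_f$ are stable under the Zariski closure $G' \subset G_f$ of $\exp(\mathfrak{n})$. This group has positive dimension and contains $A_f$.

\emph{Case 1: $C_f$ is smooth.} Then $G'$ is an abelian variety. The orbit of a point of $Z_f \setminus \partial Z$ is a complete variety of positive dimension on which $\vartheta$ has no zero. This contradicts ampleness.

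\emph{Case 2: $C_f$ is singular.} Put $\delta = \dim A_f \geq 1$ and $e' = e-\dim S$. By Lemma~\ref{linebundle}, the line bundles in $Z \setminus \partial Z$ form a dense open subset of $Z$. Let $Z'$ be an $e'$-dimensional component of its fibre over $f$. It is stable under $A_f$, and the fibres of $\psi^* : Z' \to \Pic^d(\tilde C_f)$ are $A_f$-orbits, of dimension $\delta$. Let
\[ \hat Z \subset Z_f \times \Pic^d(\tilde C_f) \]
be the closure of the graph of this map.

The first projection of $\hat Z$ is finite. Indeed, for each $(F,\tilde L)\in\hat Z$ there is an embedding $F \subset \psi_*\tilde L$ whose quotient has length $\delta$ and is supported at singular points. This holds on the graph, and it passes to the closure because the Quot scheme is proper. So $\tilde L$ is the twist of $\psi^*F/\text{torsion}$ by an effective divisor of known degree, supported over the singular points. For given $F$ this leaves finitely many possibilities.

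The fibres of the second projection of $\hat Z$ are projective of dimension at least $\delta$. By ampleness, $\vartheta$ has a zero on each of them. So some component $\hat Z_0$ of the zero set of $\vartheta$, necessarily of dimension $e'-1$, dominates the image of the second projection. A general $(F,\tilde L) \in \hat Z_0$ has $\tilde L \in \psi^*(Z')$. If $F$ were a line bundle, then $\psi^*F = \tilde L$, and $F$ would lie in the $A_f$-orbit of a point of $Z'$. This is impossible, since $\vartheta$ has no zero on $Z'$.

Hence the sheaves in $(\partial Z)_f$ that are not line bundles form a set of dimension at least $e'-1$. Letting $f$ vary, those in $\partial Z$ form a closed set of dimension at least $e-1$. This set contains a component of $\partial Z$, contradicting Lemma~\ref{linebundle}.

Both cases are impossible, so $S=B$. \epf

\section{Proofs of the main theorems} \label{conclusion}

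\noindent\textsc{Proof of Theorem~\ref{constancy}.} Fix the boundary terms. By Theorem~\ref{dominance}, the locus $W$ is either empty or meets every fibre $M_f$. For non-degenerate $f$ we have $W_f = W^r_d(C_f)$, which gives the first claim.

Now $W$ is the union of the $M_\mu$ with $h^0(\mu) \geq r+1$. So in the non-resonant case Theorem~\ref{cell} gives
\begin{equation} \label{total}
\dim W = g + \rho_\Delta(r,d),
\end{equation}
and the second claim follows. \epf

\noindent\textsc{Proof of Theorem~\ref{main}.} The non-degenerate polynomials with Newton polygon $\Delta$ form an irreducible variety, on which $\dim W^r_d(C_f)$ is upper semi-continuous. So it suffices to compute the generic value. The only relation among the boundary values is $\prod(-c_i)=1$, so the non-resonant polynomials form a dense open subset.

Fix non-resonant boundary values. By (\ref{total}), the general fibre of $W \to B$ has dimension at most $\rho_\Delta(r,d)$. By Theorem~\ref{dominance}, every fibre has at least this dimension. Hence the generic value is $\rho_\Delta(r,d)$. \epf

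In particular, $\rho_\Delta$ does not depend on the coordinates or on the $\gamma_i$ chosen in Section~\ref{rulings}.

Theorem~\ref{main} also holds over an algebraically closed field of positive characteristic. The upper bound for generic $f$ uses only Section~\ref{sheaves} and the parameter count in Theorem~\ref{cell}, which are valid over any such field. The lower bound follows by lifting $f$ to characteristic zero and applying semi-continuity.

Our formula is a finite maximum rather than a closed expression, and it does not describe the components of $W^r_d(C_f)$ of smaller dimension. By Theorem~\ref{cell}, for generic $f$ the line bundles with a given connected ruling $\mu$ form a locus that is either empty or of pure dimension $g(\mu)$. Theorem~\ref{dominance} shows that enough of these loci are non-empty to compute $\dim W^r_d$. We expect that all of them are.

\begin{conjecture}
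For generic $f$ with Newton polygon $\Delta$, every connected ruling is the ruling of a line bundle on $C_f$.
\end{conjecture}

We also do not know whether a resonance can actually change the gonality sequence.

\end{document}
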